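\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{\mathbb{R}^N}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}^N}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sl}{\mathcal{S}_\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\Ls}{(-\Delta)^s}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Global Calder\'on--Zygmund regularity for fractional Bellman equations}
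\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a Calder\'on--Zygmund theory, in the interior and up to the boundary, for fully nonlinear equations of fractional order. Let $I$ be the supremum of an arbitrary uniformly elliptic family of symmetric $2s$-stable operators, with possibly singular spectral measures, and let
$$-Iu=f\quad\text{in }\Omega,\qquad u=0\quad\text{in }\RN\setminus\Omega .$$
If $f\in L^m(\Omega)$ and $m$ exceeds a finite threshold $p_\star$, we show that $u$ has $2s$ derivatives in $L^m_{loc}(\Omega)$, and we determine all $s\le t\le 2s$ and $1<p<\infty$ for which $f$ controls $u$ in $L^{t,p}(\RN)$. For $s=\frac12$ we prove that $p_\star=N$ whatever the ellipticity constant, which is optimal. This follows from a nonlocal form of Aleksandrov's determinant inequality, which we derive from the complex Monge--Amp\`ere equation.
\end{abstract}

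\maketitle

\section{Introduction}

\noindent This paper is concerned with the Calder\'on--Zygmund regularity of the solution to the nonlinear Dirichlet problem
\begin{equation}\tag{P}\label{P}
\left\{\begin{aligned}-Iu&=f&&\text{in }\Omega,\\ u&=0&&\text{in }\RN\setminus\Omega.\end{aligned}\right.
\end{equation}
Throughout, $N\ge2$, $s\in(0,1)$, $f\in L^m(\Omega)$, and $\Omega$ is a bounded Lipschitz domain with the uniform exterior ball property (for instance, a $C^2$ or a convex domain). To define $I$, put $S_yu(x):=u(x+y)+u(x-y)-2u(x)$ and, for a finite measure $\mu\ge0$ on $\Sp$,
$$D_\theta u(x):=\int_0^\infty S_{r\theta}u(x)\frac{dr}{r^{1+2s}},\qquad L_\mu u:=\int D_\theta u\,d\mu(\theta),\qquad A_\mu:=\int\theta\otimes\theta\,d\mu(\theta).$$
The $L_\mu$ are the generators of the symmetric $2s$-stable processes, and the uniform measure gives a multiple of $-\Ls$. For $0<\lambda\le\frac1N$, let $\Sl$ be the set of all $\mu$ with $\mu(\Sp)\le1$ and $A_\mu\ge\lambda\,\mathrm{Id}$. Given any nonempty $\K\subset\Sl$, we set
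$$Iu:=\sup_{\mu\in\K}L_\mu u,\qquad \M u:=\sup_{\mu\in\Sl}L_\mu u .$$
Infima are covered by changing the sign of $u$.

For $I=-\Ls$, Abdellaoui, Fern\'andez, Leonori and Younes \cite{AFLY} studied which Bessel potential spaces $L^{t,p}(\RN)$ contain the solution. They observed that their method extends to other operators when a representation formula and pointwise bounds for the Green function are available. We answer their question for \eqref{P}, where neither is at hand.

Two examples indicate what one can hope for. The first is $\mathbf u=(1-|x|^2)_+^s$. Its restriction to any line is a one-dimensional torsion function, so $D_\theta\mathbf u$ equals the same negative constant in $B_1$ for all $\theta$. Hence $\mathbf u$ solves \eqref{P} with a constant datum for every $I$. By Hardy's inequality, $\mathbf u\notin L^{t,p}(\RN)$ when $t\ge s+\frac1p$ (see also \cite[Proposition 1.1]{AFLY}). The second example shows that, in contrast with the fractional Laplacian, data of low summability must be excluded.

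\begin{proposition}\label{example}
Let $1\le m<N$, $\Omega=B_1$ and $I=\M$. If $\lambda$ is small enough, there are bounded data $f_k$ with $\|f_k\|_{L^m(\Omega)}\to0$ whose solutions satisfy $\inf_k\|u_k\|_{L^1(\Omega)}>0$.
\end{proposition}

We therefore introduce a threshold. Let $\bar p:=\max\{N,\frac N{2s}\}$. Let $p_\star=p_\star(N,s,\lambda)$ be the infimum of the exponents $q>\bar p$ for which there is $C>0$ such that
\begin{equation}\label{MP}
\sup u\le C\,\|(\M u)^-\|_{L^q(\{u>0\})}\qquad\text{for all }u\in C^2_b(\RN)\text{ with }u\le0\text{ outside }B_1 .
\end{equation}
Our first result is the fractional counterpart of Caffarelli's $W^{2,p}$ theorem.

\begin{theorem}\label{interior}
The exponent $p_\star$ is finite. For every $p_\star<p<\infty$ the following hold.
\begin{itemize}
\item[i)] For all $u\in L^{2s,p}(\RN)$,
$$\|\Ls u\|_{L^p(\RN)}\le C\,\|Iu\|_{L^p(\RN)}.$$
\item[ii)] If $u\in C(\RN)\cap L^{2s,p}_{loc}(B_4)$, $|u|\le T(1+|x|)^s$ and $\eta\in C_c^\infty(B_1)$, then
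$$\|\eta u\|_{L^{2s,p}(\RN)}\le C\,\|\eta\|_{C^2}\big(\|Iu\|_{L^p(B_2)}+T\big).$$
\end{itemize}
The constants depend only on $N,s,\lambda,p$.
\end{theorem}

Up to the boundary we obtain the following sharp statement.

\begin{theorem}\label{global}
Let $p_\star<m<\infty$ and $f\in L^m(\Omega)$. Then \eqref{P} has a unique solution $u$. If $s\le t\le2s$ and $1<p<\infty$ satisfy
\begin{equation}\label{range}
t<s+\frac1p\qquad\text{and}\qquad t-\frac Np\le 2s-\frac Nm,
\end{equation}
then there is $C=C(N,s,\lambda,t,p,m,\Omega)$ such that
$$\|u\|_{L^{t,p}(\RN)}\le C\,\|f\|_{L^m(\Omega)}.$$
\end{theorem}

For equations of order one we can compute the threshold.

\begin{theorem}\label{half}
If $s=\frac12$, then $p_\star=N$ for every $\lambda$. In particular, for every such operator $I$,
$$\|\nabla u\|_{L^p(\RN)}\le C\,\|Iu\|_{L^p(\RN)}\qquad\text{for all }N<p<\infty\text{ and }u\in W^{1,p}(\RN),$$
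and Theorem \ref{global} holds for all $N<m<\infty$.
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item[a)] The range \eqref{range} cannot be enlarged for any $I$. The first condition is forced by $\mathbf u$ and the second by scaling.
\item[b)] By Proposition \ref{example}, the condition $m>N$ in Theorem \ref{half} cannot be replaced by $m>N-\e$. We leave the endpoint $m=N$ open.
\item[c)] For $s\neq\frac12$ we do not know whether $p_\star=\bar p$. If $\bar p<m<p_\star$, the estimate of Theorem \ref{global} is false for $\M$ in $B_1$. Indeed, it would give $\|u\|_\infty\le C\|f\|_m$ by Sobolev embedding, and then \eqref{MP} with $q=m$ by comparison.
\item[d)] If $t<2s$ and both inequalities in \eqref{range} are strict, the estimate also holds in $W^{t,p}(\RN)$, because $L^{t+\e,p}\subset W^{t,p}$.
\end{itemize}
\end{remark}

We now compare these results with earlier work, starting with \emph{linear} equations. Whole space $L^p$ estimates go back to \cite{DK,Zh}, and kernels depending on $x$ are treated in \cite{DJK,Ry}. Global estimates for the fractional Poisson problem are available in smooth domains \cite{Gr}, under limited smoothness \cite{AFLY,AG}, and in Lipschitz domains \cite{CFR,MY}.

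For \emph{fully nonlinear} equations of second order, the $W^{2,p}$ estimate is due to Caffarelli \cite{Ca} for $p>N$. Escauriaza \cite{Es} lowered the exponent by using the integrability of Green functions. In the nonlocal case there is a rich H\"older and Schauder theory \cite{CS1,CS2,Se}, and stable operators form the natural class for boundary regularity \cite{RS}. Much less is known for $L^p$ data. Guillen and Schwab \cite{GS} proved an Aleksandrov--Bakelman--Pucci estimate for the finite-dimensional family $d\mu=(A\theta\cdot\theta)\,d\theta$, where a Riesz potential of $u$ solves a second order equation. For that family Yu \cite{Yu} obtained $W^{2s,\e}$ estimates. Kitano \cite{Ki}, whose work is the closest to ours, obtained interior $L^{2s,p}$ estimates for the same family and described the general question as largely open. Some restriction on the kernels is needed: Jiang and Xu \cite{JX} showed that for kernels merely comparable to $|y|^{-N-2s}$ even the maximum principle can fail in every $L^p$, $p<\infty$. Theorems \ref{interior} and \ref{global} cover all elliptic families of symmetric homogeneous kernels, with no reduction to a local equation.

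Before describing the proofs we fix the notion of solution. The almost everywhere meaning of $Iu$ is explained after Lemma \ref{directional}.

\begin{definition}
Let $m>\bar p$. A \emph{solution} to \eqref{P} is a function $u\in C(\RN)\cap L^{2s,m}_{loc}(\Omega)$ that vanishes outside $\Omega$ and satisfies $-Iu=f$ a.e.\ in $\Omega$.
\end{definition}

As in Krylov's treatment of local Bellman equations \cite{Kr}, we estimate the sharp function of $\Ls u$. We use neither an Evans--Krylov theorem nor a $W^{2s,\e}$ estimate. Instead we argue by compactness, in the spirit of \cite{Se}. Second differences of a limit of approximate solutions are supersolutions, and this forces the limit to be convex. We then find a single $\mu\in\K$ for which the approximate solution nearly solves the linear equation in $L^1$, and Plancherel's theorem finishes the argument. The only nonlinear input is \eqref{MP}.

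Theorem \ref{half} thus reduces to a sharp maximum principle. Guillen and Schwab \cite{GS} identified the lack of a nonlocal Monge--Amp\`ere operator as the main obstacle to such results. For order one, this role can be played by the complex Monge--Amp\`ere operator in $\C^N$, with data concentrated near $\RN$. The outcome has the form of Aleksandrov's classical inequality and needs no uniform ellipticity.

\begin{theorem}\label{aleksandrov}
Let $s=\frac12$, let $u\in C_b^2(\RN)$ with $u\le0$ outside $B_1$, and let $h\ge0$ be measurable on $U:=\{u>0\}$. Suppose that for a.e.\ $x\in U$ there is a finite measure $\mu\ge0$ with $\det A_\mu>0$ and
$$-L_\mu u(x)\le h(x)\,(\det A_\mu)^{1/N}.$$
Then
$$\int_{B_1}\exp\Big(\frac{c_N\,u^+}{\|h\|_{L^N(U)}}\Big)dx\le C_N,\qquad\text{and}\qquad \sup u\le C_{N,q}\|h\|_{L^q(U)}\quad\text{for every }q>N .$$
\end{theorem}

The second bound fails for $q=N$ already for $(-\Delta)^{1/2}$. Complex Monge--Amp\`ere measures carried by $\RN$ were studied by Bedford and Taylor \cite{BT}. Comparison with an auxiliary Monge--Amp\`ere equation, followed by a level set iteration, is the method of Guo, Phong and Tong \cite{GPT} in K\"ahler geometry. Our use of a plurisubharmonic function on real lines resembles the use of a polynomial in Guth's work \cite{Gu}.

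For other $s$ we only need \eqref{MP} for some finite $q$. Following the scheme of Fabes and Stroock \cite{FS}, we get it from a reverse inequality for Green measures. That inequality comes from an entropy bound, related to the Fisher information estimates of \cite{BR,DGPR} and to the structure theorem of \cite{DR}.

Section \ref{tools} contains preliminary estimates and a Liouville lemma. In Section \ref{maximum} we prove Theorem \ref{aleksandrov} and the assertions on $p_\star$. Section \ref{CZ} completes the proofs of Theorems \ref{interior}, \ref{global} and \ref{half}. Proposition \ref{example} is proved in the appendix.

\subsection*{Notation} We fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$, and put $\chi_R:=\chi(\cdot/R)$. We write $\av{f}{q,B}:=(|B|^{-1}\int_B|f|^q)^{1/q}$, $M_qf(x):=\sup_r\av{f}{q,B_r(x)}$, $D^*u:=\sup_{\theta\in\Sp}|D_\theta u|$ and $\delta:=\dist(\cdot,\partial\Omega)$. Data are extended by zero outside $\Omega$. We often use that $\M$ is subadditive and that $Iu-Iv\le\M(u-v)\le D^*(u-v)$.

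\subsection*{Function spaces} For $0<t<2$ and $1<p<\infty$, $L^{t,p}(\RN)$ is the completion of $C_c^\infty(\RN)$ under $\|u\|_p+\|(-\Delta)^{t/2}u\|_p$. We write $u\in L^{t,p}_{loc}(U)$ if $\eta u\in L^{t,p}(\RN)$ for all $\eta\in C_c^\infty(U)$. If $p>\bar p$, there are exponents
\begin{equation}\label{gamma}
(2s-1)^+<\gamma<\gamma'<\min\{1,\,2s-N/p\},
\end{equation}
and then $L^{2s,p}(\RN)\subset C^{\gamma'}(\RN)$.

\section{Preliminary estimates and tools}\label{tools}

\subsection{Directional operators and barriers}

\begin{lemma}\label{directional}
If $\bar p<p<\infty$, then $\|D^*u\|_p\le C\|\Ls u\|_p$ for all $u\in C_c^\infty(\RN)$.
\end{lemma}

\begin{proof}
Up to a constant, $D_\theta u$ is obtained from $\Ls u$ through the multiplier $|\theta\cdot\xi|^{2s}/|\xi|^{2s}$. Write $|\tau|^{2s}=\sum_{j\ge0}2^{-2sj}\psi(2^j\tau)$ on $[-1,1]$, with $\psi\in C_c^\infty(\R\setminus\{0\})$. By the Marcinkiewicz theorem, $\psi(2^j\xi_1/|\xi|)$ and $\psi'(2^j\xi_1/|\xi|)\xi_2/|\xi|$ are $L^p$ multipliers, uniformly in $j$. Rotating, and integrating along the arc from $\theta$ to $\theta'$, we get
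$$\|D_\theta u-D_{\theta'}u\|_p\le C\sum_j2^{-2sj}\min\{1,2^j|\theta-\theta'|\}\,\|\Ls u\|_p\le C|\theta-\theta'|^a\|\Ls u\|_p$$
for any $a<\min\{1,2s\}$, as well as $\|D_\theta u\|_p\le C\|\Ls u\|_p$. Choose $\frac{N-1}p<b<a$. For each $x$ apply the embedding $W^{b,p}(\Sp)\subset C(\Sp)$ to $\theta\mapsto D_\theta u(x)$, and integrate the $p$-th power in $x$.
\end{proof}

By density, $(D_\theta u)_\theta\in L^p(\RN;C(\Sp))$ is defined for every $u\in L^{2s,p}(\RN)$, and hence so is $Iu$. Call a continuous function \emph{tame} if it is $O((1+|x|)^b)$ for some $b<2s$. For tame $u\in L^{2s,p}_{loc}(U)$ we put $D_\theta u=D_\theta(\eta u)+D_\theta((1-\eta)u)$ in the interior of $\{\eta=1\}$, where $\eta\in C_c^\infty(U)$.

We shall localize by means of the identity
$$[D_\theta,\eta]u:=D_\theta(\eta u)-\eta D_\theta u=uD_\theta\eta+\int_\R\big(\eta(\cdot+r\theta)-\eta\big)\big(u(\cdot+r\theta)-u\big)\frac{dr}{|r|^{1+2s}}.$$
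Let $\eta\in C_c^\infty(B_R)$, let $U$ be the $\kappa$-neighbourhood of $\supp\eta$ with $\kappa\le1$, and let $(2s-1)^+<\gamma<1$. Splitting the integral at $|r|=\kappa$ gives
\begin{equation}\label{comm}
|[D_\theta,\eta]u(x)|\le C_R\,\kappa^{-2}\|\eta\|_{C^2}\big(\|u\|_\infty+[u]_{C^\gamma(U)}\big)(1+|x|)^{-1-2s}.
\end{equation}
The left side vanishes outside the tube $B_R+\R\theta$.

\begin{lemma}\label{barriers}\leavevmode
\begin{itemize}
\item[i)] If $0<b<2s$, $h>0$ and $\rho(x)=(h^2+|x|^2)^{1/2}$, then $D^*\rho^b\le C\rho^{b-2s}$, with $C$ independent of $h$.
\item[ii)] If $k$ is large, then $\M(-e^{-k|x|^2})\le0$ for $|x|\ge1$.
\item[iii)] If $0<\beta<s$ and $d(x)=(|x|-1)_+$, then $\M d^\beta\le-c\,d^{\beta-2s}$ in $\{0<d<d_0\}$ for some $c,d_0>0$.
\end{itemize}
\end{lemma}

\begin{proof}
For i), use $|S_y\rho^b(x)|\le C|y|^2\rho(x)^{b-2}$ if $|y|\le\rho(x)/2$, and $|S_y\rho^b(x)|\le C|y|^b$ otherwise. For ii),
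$$e^{k|x|^2}S_y(e^{-k|\cdot|^2})(x)=2e^{-k|y|^2}\cosh(2kx\cdot y)-2\ge4k^2(x\cdot y)^2e^{-k|y|^2}-2(1-e^{-k|y|^2}),$$
so $e^{k|x|^2}L_\mu e^{-k|x|^2}\ge c\lambda k^{1+s}|x|^2-Ck^s$. For iii), take $x=(1+d)e$ with $|e|=1$, and rescale by $d$. By dominated convergence, as $d\to0$,
$$d^{2s-\beta}D_\theta d^\beta(x)\to\kappa_\beta|\theta\cdot e|^{2s}\quad\text{uniformly in }\theta,\qquad\kappa_\beta:=\int_0^\infty\frac{(1+r)^\beta+(1-r)_+^\beta-2}{r^{1+2s}}dr .$$
Now $\kappa_\beta$ is convex in $\beta$, $\kappa_{0+}<0$, and $\kappa_s=0$ because $x_+^s$ is $s$-harmonic on the half-line. So $\kappa_\beta<0$. Finally $\int|\theta\cdot e|^{2s}d\mu\ge\lambda$ for $\mu\in\Sl$.
\end{proof}

\subsection{Consequences of the maximum principle} In this subsection $p_\star<q<\infty$, so that \eqref{MP} holds.

\begin{lemma}\label{strongMP}\leavevmode
\begin{itemize}
\item[i)] Let $u$ be tame, let $U=\{u>0\}$ lie in a ball of radius $r$, and let $u\in L^{2s,q}_{loc}(U)$. Then
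$$\sup u\le Cr^{2s-N/q}\|(\M u)^-\|_{L^q(U)}.$$
\item[ii)] Let $z\in C_b(\RN)\cap L^{2s,q}_{loc}(B_r)$ satisfy $\M z\ge a-f$ in $B_r$, where $a\in\R$. Then
$$a\le Cr^{-2s}\|z\|_\infty+C\av{f}{q,B_r}.$$
\end{itemize}
\end{lemma}

\begin{proof}
By scaling, $r=1$. In $U$ we have $\M u^+\ge\M u$. Let $u_\e$ be a mollification of $u^+$ and let $\kappa>0$. For small $\e$, the set $\{u_\e>\kappa\}$ lies in the compact set $\{u\ge\kappa/2\}$. On this set $D^*(u_\e-u^+)\to0$ in $L^q$, by Lemma \ref{directional}. Apply \eqref{MP} to $u_\e-\kappa$, then let $\e\to0$ and $\kappa\to0$. This proves i).

For ii), assume $a>0$ and take $\zeta\in C_c^\infty(B_1)$ with $\zeta(0)>0$ and $D^*\zeta\le1$. Part i) applied to $z-\|z\|_\infty+a\zeta$ gives $a\zeta(0)-2\|z\|_\infty\le C\|f\|_{L^q(B_1)}$.
\end{proof}

\begin{lemma}\label{liouville}
Let $w_k$ be smooth functions with $|w_k|\le C(1+|x|)^\beta$, $0<\beta<2s$, and $(\M w_k)^-\to0$ in $L^q_{loc}(\RN)$. Suppose that $w_k\to w$ locally uniformly, and that
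$$\sup_{R\ge1}\av{w}{q,B_R}<\infty,\qquad\lim_{R\to\infty}R^{-N}\int w\chi_R=0 .$$
Then $w\le0$.
\end{lemma}

\begin{proof}
Fix $\beta<b<2s$. There are $\e_k\to0$ with $|w_k-w|\le\e_k(1+|x|^2)^{b/2}$. Let $\phi$ be smooth and tame, and suppose that $E=\{w>\phi\}$ lies in a ball of radius $r$. Applying Lemma \ref{strongMP} i) to $w_k-\phi-\e_k(1+|x|^2)^{b/2}$ and letting $k\to\infty$, we get
\begin{equation}\label{test}
\sup(w-\phi)\le Cr^{2s}\big(|E|/r^N\big)^{1/q}\sup_E(\M\phi)^+ .
\end{equation}
Assume that $\sup w>0$.

\emph{Step 1: $w$ is bounded above.} Let $h\ge1$ and $\rho=(h^2+|x|^2)^{1/2}$. The quotient $w/\rho^b$ attains its maximum $K>0$ at some $x_1$. Put $\rho_1=\rho(x_1)$ and $\phi=K\rho^b-\frac18K\rho_1^b\chi_{\rho_1/4}(\cdot-x_1)$. Then $E\subset B_{\rho_1/2}(x_1)\subset B_{2\rho_1}$, and $w\ge\frac18K\rho_1^b$ on $E$. By \eqref{test} and Lemma \ref{barriers} i), $|E|\ge c\rho_1^N$. Hence $Kh^b\le K\rho_1^b\le C\av{w}{q,B_{2\rho_1}}\le C$. Thus $w\le C(1+|x|^2/h^2)^{b/2}$, and we let $h\to\infty$.

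\emph{Step 2: growth of level sets.} Let $z=\sup w-w$ and $E_\tau=\{z\ge\tau\}$. There are $\sigma,c\in(0,1)$ such that, for all cubes $Q$ and all $\tau>0$,
\begin{equation}\label{growth}
|E_\tau\cap Q|\ge\sigma|Q|\quad\Longrightarrow\quad3Q\subset E_{c\tau}.
\end{equation}
Since \eqref{test} is invariant under translations and scaling, we may take $Q=[-4,4]^N$ and $\tau=1$. We use \eqref{test} with $\phi=\sup w-\psi$. The choice $\psi=\chi$ gives $z\ge\frac12$ in $B_1$ if $\sigma$ is close to $1$. Then the choice $\psi=\frac12(e^{-k|x|^2}-e^{-169Nk})$ gives $z\ge\psi$, by Lemma \ref{barriers} ii). This proves \eqref{growth}.

\emph{Step 3: conclusion.} If $\inf_Qz<c\tau$, then \eqref{growth} and the Calder\'on--Zygmund covering lemma \cite[Lemma 4.2]{CC} give $|E_\tau\cap Q|\le\sigma|E_{c\tau}\cap Q|$. We iterate this, using $\inf z=0$. It follows that for each $\tau>0$ the density of $E_\tau$ in $[-R,R]^N$ tends to $0$ as $R\to\infty$. Together with the $L^q$ bound, this yields $R^{-N}\int w\chi_R\to\sup w\int\chi>0$, a contradiction.
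\end{proof}

\section{The maximum principle with integrable data}\label{maximum}

\subsection{Order one: the complex Monge--Amp\`ere equation}

Here $s=\frac12$ and constants depend only on $N$. We construct one function that is a supersolution for all the operators $L_\mu$ at once.

\begin{lemma}\label{super}
Let $0\le h\in C_c^\infty(\RN)$ be positive on $\overline{B_1}$. There is $0\le W\in C_c(\RN)$, smooth in $B_2$, such that
$$-L_\mu W\ge h\,(\det A_\mu)^{1/N}\ \text{ in }B_1\text{ for every }\mu,\qquad\int_{B_1}e^{cW/\|h\|_N}\le C .$$
\end{lemma}

\begin{proof}
Assume $\|h\|_N=1$. Fix $\e>0$ such that $h(x')\ge h(x)/2$ whenever $x\in B_1$ and $|x'-x|\le\e$. We write $z=x+iy\in\C^N$ and $V''=(\partial_{z_j}\partial_{\bar z_k}V)$.

\emph{Step 1: the auxiliary equation.} Let $V_0=\frac12\log(1+|z|^2)$ be the Fubini--Study potential and $\kappa=\int_{\C^N}\det V_0''<\infty$. Yau's theorem \cite{Ya} on $\mathbb{CP}^N$ says the following. If $\Phi>0$ is smooth on $\mathbb{CP}^N$ and $\int\Phi\det V_0''=\kappa$, then there is a smooth $V$ on $\C^N$ such that $V-V_0$ is bounded, $V''>0$ and $\det V''=\Phi\det V_0''$. We use it to solve
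$$\det V''=\tfrac12\det V_0''+\frac{\kappa}{2\int\chi}\,h(x)^N\e^{-N}\chi(y/\e).$$
Let $\widetilde V(z)$ be the mean of $V$ over the ball of $\C^N$ with centre $z$ and radius $2\e$. For $x\in B_1$, let $H(x)$ be the mean of $\e V''$ over the ball of $\C^N$ with centre $x$ and radius $\e$. Since $V''>0$ and $\det^{1/N}$ is concave on positive Hermitian matrices,
\begin{equation}\label{H}
(\det H(x))^{1/N}\ge c\,h(x),\qquad\widetilde V''(z)\ge4^{-N}\e^{-1}H(x)\quad\text{for }|z-x|\le\e .
\end{equation}
Let $w$ be the restriction of $\widetilde V$ to $\RN$. Adding a constant, we arrange that $\max_{\overline{B_1}}w=w(x_0)=0$.

\emph{Step 2: restriction to lines.} For $x\in\RN$ and $\theta\in\Sp$, the function $\psi(\zeta)=\widetilde V(x+\zeta\theta)$ is smooth and subharmonic on $\C$, and $\psi=\log(1+|\zeta|)+O(1)$. Hence $\nu=\Delta\psi/2\pi$ is a probability measure, and the Riesz representation reads
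\begin{equation}\label{riesz}
w(x+r\theta)=w(x)+\int_\C\log|1-r/a|\,d\nu(a),\qquad r\in\R .
\end{equation}
We have $\int_0^\infty\log|1-r^2/a^2|\,r^{-2}dr=\pi|\mathrm{Im}\,a|/|a|^2$, and the integral of the absolute value is at most $C/|a|$. By Fubini's theorem and \eqref{H}, for $x\in B_1$,
$$D_\theta w(x)=\frac12\int_\C\frac{|\mathrm{Im}\,a|}{|a|^2}\Delta\psi(a)\,da\ge\frac c\e\,\big(H(x)\theta\cdot\theta\big)\int_{|a|<\e}\frac{|\mathrm{Im}\,a|}{|a|^2}\,da=4c\,H(x)\theta\cdot\theta .$$
Integrating in $\theta$ and using the inequality between arithmetic and geometric means, we obtain
\begin{equation}\label{Lw}
L_\mu w\ge c\,\mathrm{tr}(HA_\mu)\ge c\,h\,(\det A_\mu)^{1/N}\quad\text{in }B_1 .
\end{equation}

\emph{Step 3: the size of $w$.} By \eqref{riesz} at $x_0$ and Jensen's inequality,
$$\int_0^2e^{-w(x_0+r\theta)/2}dr\le\sup_{a\ne0}\int_0^2|1-r/a|^{-1/2}dr\le C .$$
Polar coordinates around $x_0$ give $\int_{B_1}e^{-w/2}\le C$. On a line through the origin we have $\psi\le0$ on $[-1,1]$. So $\psi$ lies below the Green function $\log|\zeta+\sqrt{\zeta^2-1}|$ of $\C\setminus[-1,1]$, and $w(x)\le\log^+(2|x|)$.

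Consequently $\chi_2(\log8-w)\ge0$, and $D_\theta[\chi_2(\log8-w)]\le-D_\theta w+C$ in $B_1$. Moreover $D_\theta(4-|x|^2)_+^{1/2}=-\pi$ in $B_2$ for every $\theta$. In view of \eqref{Lw}, the function
$$W=C_2\big[\chi_2(\log8-w)+C_1(4-|x|^2)_+^{1/2}\big]$$
has the required properties for suitable $C_1,C_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{aleksandrov}]
Let $h_0=\inf_\mu(L_\mu u)^-/(\det A_\mu)^{1/N}$, the infimum being over all $\mu$ with $\det A_\mu>0$. This function is bounded and upper semicontinuous, and $h_0\le h$ a.e.\ in $U$. For $k>0$ the set $U_k=\{u\ge k\}$ is compact. We can therefore choose $0\le h_1\in C_c^\infty(\RN)$ with $h_1>h_0\mathbf 1_{U_k}$ on $\overline{B_1}$ and with $\|h_1\|_N$ arbitrarily close to $\|h_0\|_{L^N(U_k)}$. Let $W$ be given by Lemma \ref{super} for $h_1$.

Suppose $u-k-W$ has a positive maximum at $x$. Then $x\in U_k$ and $D_\theta u(x)\le D_\theta W(x)$ for all $\theta$. This gives $h_0(x)\ge h_1(x)$, which is false. So $u-k\le W$, and
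$$\int_{B_1}\exp\big(c(u-k)^+/\|h\|_{L^N(U_k)}\big)\le C .$$
Letting $k\to0$ proves the first estimate. For $l>k$ and $r<\infty$, the same inequality and H\"older's inequality give
$$(l-k)^r|U_l|\le C_r\|h\|_{L^q(U)}^r|U_k|^{r(1/N-1/q)} .$$
Choose $r$ with $r(1/N-1/q)>1$. Stampacchia's iteration lemma gives the second estimate.
\end{proof}

Taking $h=(\M u)^-/\lambda$ we obtain \eqref{MP} for all $q>N$. Thus $p_\star=N$ when $s=\frac12$.

\subsection{Arbitrary order: finiteness of the threshold}

We now allow $|\theta|\le1$ in $D_\theta$. After symmetrizing and adding a mass at the origin, each $\mu\in\Sl$ becomes an even probability measure on $\overline{B_1}$, with the same $L_\mu$ and $A_\mu$. Let $X$ be $\RN$ or $\T=\RN/\mathbb Z^N$. A finite measure $J=G(dx)\mu_x(d\theta)$ on $X\times\overline{B_1}$ is called \emph{admissible} if the $\mu_x$ are even probability measures with $A_{\mu_x}\ge\lambda\,\mathrm{Id}$. This property is preserved by convolution in $x$ with nonnegative kernels and by vague limits.

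\begin{lemma}\label{entropy}
Let $J$ be an admissible probability measure over $\T$ such that $|\int D_\theta\psi\,dJ|\le K\|\psi\|_{C^s}$ for all $\psi\in C^\infty(\T)$. Then $G$ has a density, and $\int G\log G\le C(N,s,\lambda)(1+K)$.
\end{lemma}

\begin{proof}
Let $P_t$ be the Poisson kernel of $\RN$, acting on periodic measures. By lower semicontinuity of the entropy, we may replace $J$ by $P_\tau*J$. Write $P_t*J=G(x,t)\,dx\,\mu_{x,t}(d\theta)$. In this proof $\nabla$ and $\Delta$ act on $(x,t)$. Put
$$v=(v',v_0)=(\nabla_x\log G,\partial_t\log G),\qquad\|F\|^2=\int_0^\infty\!\!\int_{\T}t\,G|F|^2\,dx\,dt .$$
All these functions are smooth up to $t=0$ and converge exponentially as $t\to\infty$, which justifies the integrations by parts below. We have $|v|\le Ct^{-1}e^{-ct}$ with universal constants, and $tv_0\le1$.

For a measure $\nu\ge0$ on $\T$, let $\mathcal F(\nu,t)=\int|\nabla(P_t*\nu)|^2/(P_t*\nu)\,dx$. This is convex and homogeneous in $\nu$. Since $\Delta(G\log G)=|\nabla G|^2/G$, and likewise for any smooth positive $\nu$,
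\begin{equation}\label{debruijn}
\int_0^\infty t\,\mathcal F(\nu,t)\,dt=\int\nu\log\frac{\nu}{\int\nu}.\qquad\text{In particular,}\quad E:=\int G\log G=\|v\|^2 .
\end{equation}

\emph{Step 1: three quadratic estimates.} If $Ga$ is harmonic, then $\Delta(Ga^2)=2G|\nabla a|^2$. For the moments $a_\alpha=\int\theta^\alpha d\mu_{x,t}$, which satisfy $|a_\alpha|\le1$, this gives
\begin{equation}\label{moments}
\|\nabla a_\alpha\|^2\le\tfrac12 .
\end{equation}
For the components of $v'$, integration of the same identity against $t^3$ gives $\|t\nabla_xv\|^2=3\|v'\|^2$. A direct computation using $\Delta G=0$ shows that $\frac d{dt}\int G(v_0^2-|v'|^2)\,dx=-\int Gv_0|v|^2dx$. Integrating against $t^2/2$ and using $tv_0\le1$, we get $\|v_0\|^2-\|v'\|^2\le E/2$. Therefore
\begin{equation}\label{hardy}
\|t\nabla_xv\|^2\ge\tfrac34E .
\end{equation}
For $\zeta\in\C^N$ with $|\zeta|\le2ct$ and $c$ small, the holomorphic extension of the kernel satisfies $|P_t(x+\zeta)/P_t(x)-1|\le\frac12$. Let $V(x,t)=\sup_{|\zeta|\le ct}|v(x+\zeta,t)|$. From $\nabla G(\cdot,t)=P_{t/2}*\nabla G(\cdot,t/2)$ and the Cauchy--Schwarz inequality, $GV^2\le16\,P_{t/2}*(G|v|^2)(\cdot,t/2)$. With Cauchy's estimates, this gives
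\begin{equation}\label{analytic}
\|V\|^2\le64E,\qquad t^{|\alpha|}|\partial_x^\alpha v|\le\alpha!\,C^{|\alpha|}V .
\end{equation}

\emph{Step 2: the test function.} Define $\psi_t\in C^\infty(\T)$ by
$$\int\psi_t\,d\nu=\int\big(2v\cdot\nabla(P_t*\nu)-|v|^2P_t*\nu\big)dx .$$
For $\nu\ge0$ this is at most $\mathcal F(\nu,t)$, with equality for $\nu=G$. The bound on $v$ gives $\|\psi_t\|_{C^s}\le Ct^{-2-s}e^{-ct}$. So $\psi=\int_0^\infty t^{1+2s}\psi_t\,dt$ is smooth and $\|\psi\|_{C^s}\le C$. Set
$$Q(r,t)=\int\big(\psi_t(x+r\theta)-\psi_t(x)\big)dJ,\qquad\Theta(\rho)=\int_0^\infty t\,Q(\rho t,t)\,dt .$$
The hypothesis and the substitution $r=\rho t$ yield
\begin{equation}\label{balance}
-CK\le\frac12\int D_\theta\psi\,dJ=\int_0^\infty\Theta(\rho)\,\rho^{-1-2s}d\rho .
\end{equation}

\emph{Step 3: short jumps.} Using $\nabla(G\mu_{x,t})=Gv\mu_{x,t}+G\nabla\mu_{x,t}$, we find
$$Q(r,t)=-\int G\int|v(x+r\theta,t)-v(x,t)|^2d\mu_{x,t}\,dx+2\int G\int v(x+r\theta,t)\cdot\nabla\mu_{x,t}(d\theta)\,dx .$$
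Let $r=\rho t$ with $\rho$ small, and expand $v$ in its Taylor series. We have $\nabla a_\alpha=0$ for $|\alpha|\le1$. So, by \eqref{moments} and \eqref{analytic}, the second term contributes at most $C\rho^2\sqrt E$ to $\Theta(\rho)$. In the first term, $v(x+r\theta,t)-v(x,t)=\rho t\,(\theta\cdot\nabla_x)v+O(\rho^2V)$. Ellipticity and \eqref{hardy} then provide $\rho_0=\rho_0(N,\lambda)$ such that
\begin{equation}\label{short}
\Theta(\rho)\le\rho^2\big(-\tfrac\lambda4E+C\sqrt E\big)\qquad\text{for }\rho\le\rho_0 .
\end{equation}

\emph{Step 4: long jumps.} Let $G^r$ be the image of $J$ under $(x,\theta)\mapsto x+r\theta$. Then $Q(r,t)\le\mathcal F(G^r,t)-\mathcal F(G,t)$. For $0<\e\le\frac12$ and $y\in\RN$, put $k_y(x)=\int P_\e(y-\rho\theta)\,d\mu_x(\theta)$. This function does not depend on $t$. It satisfies
$$\int_{\RN}k_y(x)\,dy=1,\qquad\sup_xk_y\le(1+2\rho/\e)^{N+1}\inf_xk_y .$$
By the semigroup property, for $r=\rho t$,
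$$(P_t*G^r)(x)=\int_{\RN}\big(P_{(1-\e)t}*(k_yG)\big)(x-ty)\,dy ,$$
and the same holds with $\nabla P$ in place of $P$ on both sides. By convexity, $\mathcal F(G^{\rho t},t)\le\int\mathcal F(k_yG,(1-\e)t)\,dy$. Hence \eqref{debruijn} gives
\begin{equation}\label{long}
\Theta(\rho)\le\frac1{(1-\e)^2}\iint k_yG\log\frac{k_yG}{\int k_yG}\,dx\,dy-E\le6\e E+4(N+1)\log(1+2\rho/\e).
\end{equation}
Insert \eqref{short} for $\rho\le\rho_0$ and \eqref{long} for $\rho>\rho_0$ into \eqref{balance}. We get $cE\le CK+C\sqrt E+C\e E+C_\e$, and it remains to take $\e$ small.
\end{proof}

\begin{proposition}\label{finite}
For all $N,s,\lambda$ we have $p_\star<\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: a Green measure.} Let $0\le u\in C_c^2(\RN)$ and $x_0\in\RN$. Then $F=(u-\M u)^+$ belongs to $C_c(\RN)$. For $\e>0$ choose a Borel map $x\mapsto\mu_x\in\Sl$ with $L_{\mu_x}u(x)\ge\M u(x)-\e$, and discard the jumps with $r<\e$. The resulting operator is $L^\e=\kappa(\Pi-1)$, with $\kappa>0$ and $\Pi$ a Markov kernel. The probability measure $G^\e=\sum_{n\ge0}\kappa^n(1+\kappa)^{-n-1}\Pi^n(x_0,\cdot)$ satisfies $\int(\phi-L^\e\phi)\,dG^\e=\phi(x_0)$ for bounded $\phi$. A vague limit $J$ of $G^\e(dx)\mu_x(d\theta)$ is admissible, has mass at most $1$, and satisfies
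\begin{equation}\label{green}
u(x_0)\le\int F\,dG,\qquad\int(\phi-D_\theta\phi)\,dJ=\phi(x_0)\quad\text{for }\phi\in C_c^\infty(\RN).
\end{equation}

\emph{Step 2: a reverse inequality.} We claim that $G$ has a density and that, for every ball $B$ of radius at most $1$,
\begin{equation}\label{reverse}
\int_BG\log^+\frac G{\av{G}{1,3B}}\le C\,G(3B).
\end{equation}
Rescale $B$ to $B_{1/8}$. The identity in \eqref{green} becomes $\int(b\phi-D_\theta\phi)\,dJ=a\phi(x_0)$, with $0\le b\le64$ and $a\ge0$. Testing it with $\eta=\chi_{1/8}$ gives
$$a\eta(x_0)+\int_{\{x\notin3B\}}D_\theta\eta\,dJ\le C\,G(3B),$$
and both terms on the left are nonnegative. For periodic $\psi$, the quantity $|[D_\theta,\eta]\psi|$ is at most $C\|\psi\|_{C^s}$ in $3B$ and at most $\|\psi\|_\infty D_\theta\eta$ outside $3B$. Testing with $\eta\psi$ therefore gives $|\int\eta D_\theta\psi\,dJ|\le CG(3B)\|\psi\|_{C^s}$. We may assume $Z=\int\eta\,dG>0$. Lemma \ref{entropy}, applied to the projection of $\eta J/Z$ on the torus, gives $\int\eta G\log(\eta G/Z)\le CG(3B)$. As $Z\le G(3B)$, this implies \eqref{reverse}.

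\emph{Step 3: higher integrability.} Let $\Phi(\tau)=\int_{\{G>\tau\}}G$, with $\tau\ge\tau_0(N)$. Almost every point of $\{G>\tau\}$ is the centre of a largest ball on which $G$ has mean $\tau$, and this ball has radius at most $1/5$. Select disjoint balls $B_i$ among them so that the $5B_i$ cover. For $\Lambda>1$, \eqref{reverse} gives
$$\Phi(\Lambda\tau)\log\Lambda\le C\tau\sum_i|B_i|\le C\,\Phi(\tau/2).$$
For $\Lambda$ large this forces a power decay of $\Phi$. Hence $\|G\|_{q/(q-1)}\le C$ for some finite $q>\bar p$. By \eqref{green},
$$\sup u\le C\|(u-\M u)^+\|_q .$$

Now let $u\in C_b^2(\RN)$ with $\{u>0\}\subset B_r$. Apply this bound to $\Psi(u)$, where $\Psi$ is a smooth convex approximation of the positive part that vanishes on $(-\infty,0]$ and has $\Psi'\le1$. Since $\M\Psi(u)\ge\Psi'(u)\M u$, we get $\sup u^+\le Cr^{N/q}\sup u^++C\|(\M u)^-\|_{L^q(\{u>0\})}$. For small $r$ the first term is absorbed, and \eqref{MP} follows by scaling.
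\end{proof}

\section{The fractional Bellman problem: global Calder\'on--Zygmund regularity}\label{CZ}

\subsection{Whole space and interior estimates} The central step is the following oscillation estimate.

\begin{proposition}\label{osc}
Let $p_\star<q<\infty$ and $\e>0$. There is $K=K(N,s,\lambda,q,\e)$ such that, for all $u\in C_c^\infty(\RN)$ and $g=\Ls u$,
$$\inf_{a\in\R}\av{g-a}{1,B_1}\le\e\sup_{R\ge1}\av{g}{q,B_R}+K\|Iu\|_{L^q(B_K)}.$$
\end{proposition}

\begin{proof}
Suppose not. Then there are families $\K_k\subset\Sl$, with operators $I_k$, and functions $u_k\in C_c^\infty(\RN)$ such that $g_k=\Ls u_k$ and $f_k=I_ku_k$ satisfy
\begin{equation}\label{contra}
\sup_{R\ge1}\av{g_k}{q,B_R}=1,\qquad f_k\to0\ \text{ in }L^q_{loc}(\RN),\qquad\inf_a\av{g_k-a}{1,B_1}\ge\e .
\end{equation}
Take $\gamma<\gamma'$ as in \eqref{gamma}, with $p=q$. We pass to subsequences freely.

\emph{Step 1: compactness.} We have $u_k=c|x|^{2s-N}*g_k$. For $R\ge1$, split $g_k$ into its parts inside and outside $B_{4R}$. The potential of the outer part has Hessian $O(R^{2s-2})$ in $B_{2R}$. To the inner part we apply the inequalities of H\"older and Young, noting that $S_y|\cdot|^{2s-N}$ has norm $C|y|^{2s}$ in $L^1$ and $C|y|^{2s-N/q}$ in $L^{q/(q-1)}$. We find affine functions $\ell_{k,R}$ such that, for $|y|\le R$,
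\begin{gather}
\|u_k-\ell_{k,R}\|_{L^\infty(B_R)}+R^{\gamma'}[u_k-\ell_{k,R}]_{C^{\gamma'}(B_R)}\le CR^{2s},\label{affine}\\
\|S_yu_k\|_{L^\infty(B_R)}\le C|y|^{2s-N/q}R^{N/q},\qquad\av{S_yu_k}{q,B_R}\le C|y|^{2s}.\label{second}
\end{gather}
Summing \eqref{affine} over dyadic radii shows that $v_k=u_k-\ell_{k,1}$ satisfies $|v_k|\le C(1+|x|)^{1+s}$. Moreover $v_k\to v$ in $C^\gamma_{loc}(\RN)$ for some $v$.

\emph{Step 2: the limit is convex.} Fix $y$. Using an almost optimal $\mu\in\K_k$ at the point $x$, we see that $\M(-S_yu_k)(x)\ge-S_yf_k(x)$. Also $R^{-N}\int\chi_RS_yv=R^{-N}\int v\,S_y\chi_R=O(R^{s-1})$. In view of \eqref{second}, Lemma \ref{liouville} gives $S_yv\ge0$. So $v$ is convex. Subtracting one more affine function from $v$ and $v_k$, we may assume $v\ge0=v(0)$.

\emph{Step 3: the limit has an integrable tail.} Let $\omega(r)=\sup_{B_r}v$. We claim that
\begin{equation}\label{tail}
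\int_1^\infty\omega(r)\,r^{-1-2s}dr<\infty,\qquad\text{and hence}\qquad\omega(r)=o(r^{2s})\ \text{ as }r\to\infty .
\end{equation}
Taking Fourier transforms, one checks that
$$\int_a^\infty\tau^{-s}\Delta e^{\tau\Delta}u_k(0)\,d\tau=-\frac1{\Gamma(s)}\int_1^\infty e^{a\sigma\Delta}g_k(0)\,\frac{(\sigma-1)^{s-1}}\sigma\,d\sigma .$$
By \eqref{contra}, the right side is bounded uniformly in $k$ and $a\ge1$. So the nondecreasing function $H(\tau)=e^{\tau\Delta}v(0)$ satisfies $\int_1^\infty\tau^{-s}H'\,d\tau<\infty$, and therefore $\int_1^\infty\tau^{-1-s}H\,d\tau<\infty$. Since $v$ is convex and nonnegative, $\omega(\sqrt\tau)\le CH(\tau)$. This proves \eqref{tail}.

\emph{Step 4: freezing the far field.} Choose $R_k\to\infty$ so slowly that $\|v_k-v\|_{L^\infty(B_{5R_k})}\to0$. By \eqref{tail} and \eqref{affine}, in $B_{5R_k}$ we have $|v_k|\le CR_k^{2s}$ and $[v_k]_{C^\gamma}\le CR_k^{2s-\gamma}$. Put $z_k=\chi_{R_k}v_k$ and $T_k=v_k-z_k$. Note that $|z_k|\le v+o(1)$ uniformly in $\RN$.

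In $B_{R_k/2}$, the function $S_{r\theta}T_k$ vanishes for $r<R_k/2$ and equals $S_{r\theta}u_k+2v_k$ for $r\ge3R_k$. For all $r\ge R_k/2$ its $C^\gamma$ seminorm there is at most $Cr^{2s-\gamma}$. So $|D_\theta T_k(x)-D_\theta T_k(0)|\le C(|x|/R_k)^\gamma$, and
\begin{equation}\label{freeze}
D_\theta u_k(x)=D_\theta z_k(x)+D_\theta T_k(0)+o(1),
\end{equation}
uniformly in $\theta$ and locally uniformly in $x$. Let $c_k=\sup_{\mu\in\K_k}L_\mu T_k(0)$, and let $\mu_k\in\K_k$ attain this value up to $1/k$. We may assume $\mu_k\rightharpoonup\mu\in\Sl$. By \eqref{freeze},
\begin{equation}\label{sandwich}
L_{\mu_k}z_k+c_k-o(1)\le f_k\le\M z_k+c_k+o(1).
\end{equation}

\emph{Step 5: a single linear equation.} Fix $\rho\ge2$ and put $\Lambda_\rho=2\int_{\rho/2}^\infty\omega(2r)r^{-1-2s}dr$. The second inequality in \eqref{sandwich} gives
$$\M(\chi_\rho z_k)\ge-c_k-\Lambda_\rho-o(1)+f_k\quad\text{in }B_{\rho/2}.$$
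By Lemma \ref{strongMP} ii), $\limsup(-c_k)\le\Lambda_\rho+C\rho^{-2s}\omega(2\rho)$. Letting $\rho\to\infty$ and using \eqref{tail}, we get $\liminf c_k\ge0$.

Next we test the first inequality in \eqref{sandwich} with $0\le\phi\in C_c^\infty(\RN)$. The integral $\int\phi\,S_{r\theta}z_k$ is $O(r^2)$ for $r\le1$ and $O(1+\omega(Cr))$ for $r\ge1$. So we can pass to the limit:
$$\int_{\Sp}\int_0^\infty\Big(\int\phi\,S_{r\theta}v\Big)\frac{dr}{r^{1+2s}}\,d\mu(\theta)+(\limsup c_k)\int\phi\le0 .$$
Both terms are nonnegative, so both vanish. Thus $c_k\to0$, and $v$ is affine on every line with direction in $\supp\mu$. Being nonnegative, $v$ is constant on these lines. Their directions span $\RN$, so $v\equiv0$. Therefore $z_k\to0$ uniformly and in $C^\gamma_{loc}$. Moreover $(L_{\mu_k}z_k)^+\to0$ in $L^1_{loc}$ by \eqref{sandwich}, and $\int\phi L_{\mu_k}z_k\to0$. Hence
\begin{equation}\label{L1}
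L_{\mu_k}z_k\to0\quad\text{in }L^1_{loc}(\RN).
\end{equation}

\emph{Step 6: conclusion.} Averaging \eqref{freeze} in $\theta$ gives $\Ls z_k=g_k-a_k+o(1)$ for some constants $a_k$. These are bounded, since $\Ls z_k\to0$ as distributions. By \eqref{comm} and the remark following it, $[D_\theta,\chi]z_k\to0$ in $L^2\cap L^q$, uniformly in $\theta$. So $\Ls(\chi z_k)$ is bounded in $L^q$, and by Lemma \ref{directional} so is $\chi L_{\mu_k}z_k$. As $q>2$, \eqref{L1} shows that $\chi L_{\mu_k}z_k\to0$ in $L^2$. Hence $L_{\mu_k}(\chi z_k)\to0$ in $L^2(\RN)$.

Since $\int|\theta\cdot\xi|^{2s}d\mu_k\ge\lambda|\xi|^{2s}$, Plancherel's theorem gives $\Ls(\chi z_k)\to0$ in $L^2$. Thus $g_k-a_k\to0$ in $L^2(B_1)$, which contradicts \eqref{contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{interior}]
By Proposition \ref{finite}, $p_\star<\infty$. Fix $p_\star<q<p$. Let $u\in C_c^\infty(\RN)$ and $g=\Ls u$. After translation and scaling, Proposition \ref{osc} bounds the sharp function of $g$:
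$$g^\#\le C\e M_qg+C_\e M_q(Iu).$$
The theorems of Fefferman--Stein and Hardy--Littlewood give $\|g\|_p\le C\e\|g\|_p+C_\e\|Iu\|_p$. Taking $\e$ small proves i) for test functions. Lemma \ref{directional} extends it to $L^{2s,p}(\RN)$.

In ii), replacing $u$ by $\chi_3u$ changes $Iu$ in $B_2$ by at most $CT$. So we may assume $|u|\le CT$. For $1\le a<b\le2$, take a standard cutoff $\zeta\ge0$ equal to $1$ on $B_a$ and supported in $B_{(a+b)/2}$. We have $|I(\zeta u)-\zeta Iu|\le\sup_\theta|[D_\theta,\zeta]u|$. By i), \eqref{comm} and interpolation,
\begin{align*}
[u]_{C^{\gamma'}(B_a)}\le C\|\zeta u\|_{L^{2s,p}}&\le C\|Iu\|_{L^p(B_2)}+C(b-a)^{-4}\big(T+[u]_{C^\gamma(B_b)}\big)\\
&\le\tfrac12[u]_{C^{\gamma'}(B_b)}+C\|Iu\|_{L^p(B_2)}+C(b-a)^{-C}T .
\end{align*}
The usual iteration over radii bounds $[u]_{C^{\gamma'}(B_{3/2})}$ by $C(\|Iu\|_{L^p(B_2)}+T)$. The same display with $a=1$ and $b=\frac32$ then gives ii).
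\end{proof}

\subsection{Existence and uniqueness} In the rest of this section $p_\star<m<\infty$.

\begin{lemma}\label{stability}
Let $U$ be open and $u_k\in C_b(\RN)\cap L^{2s,m}_{loc}(U)$. Suppose that $u_k\to u$ uniformly in $\RN$ and $Iu_k\to F$ in $L^m_{loc}(U)$. Then $u\in L^{2s,m}_{loc}(U)$ and $Iu=F$.
\end{lemma}

\begin{proof}
The regularity follows from Theorem \ref{interior} ii). By weak convergence, $L_\mu u\le F$ for all $\mu$ in a countable dense subset of $\K$. So $e:=F-Iu\ge0$. Now $\M(u_k-u)\ge Iu_k-Iu\to e$. Applying Lemma \ref{strongMP} ii) and letting $k\to\infty$, we get $e(x)\le C\av{e-e(x)}{m,B_r(x)}$ for small $r$. Hence $e=0$ at its Lebesgue points.
\end{proof}

\begin{proposition}\label{existence}
For every $f\in L^m(\Omega)$, problem \eqref{P} has a unique solution.
\end{proposition}

\begin{proof}
By Lemma \ref{strongMP} i), two solutions satisfy $\|u-\tilde u\|_\infty\le C\|f-\tilde f\|_m$. This gives uniqueness. With Lemma \ref{stability}, it also reduces existence to $f\in C_c^\infty(\Omega)$.

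\emph{Step 1: the equation $Vu-Iu=f$ in $\RN$, where $V\in C_b^2$ and $\inf V>0$.} Define $I^\e$ and $\M^\e$ by discarding the jumps with $r<\e$, and let $\kappa=\e^{-2s}/s$. The map $u\mapsto(f+I^\e u+\kappa u)/(V+\kappa)$ is a contraction on bounded uniformly continuous functions. Its fixed point solves $Vu_\e-I^\e u_\e=f$.

A bounded function $z$ with $Vz-\M^\e z\le A$, where $A\ge0$, satisfies $z\le A/\inf V$. We apply this in turn to $\pm u_\e$, to $u_\e(\cdot+y)-u_\e$ and to $-S_yu_\e$. It shows that the $u_\e$ are uniformly bounded, uniformly Lipschitz, and satisfy $S_yu_\e\ge-C|y|^2$. Let $u$ be a locally uniform limit and let $\tilde u_\e$ be its mollifications. In the sense of distributions, $L_\mu u\le Vu-f$ for all $\mu\in\K$. Together with semiconvexity, this gives $|I\tilde u_\e|\le C$.

If $w$ is any of the functions $u_\e,\tilde u_\e$, then $y\mapsto S_yw(x)+C|y|^2$ is convex and nonnegative. Hence
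$$\sup_{|y|\le r}|S_yw(x)|\le Cr^2+\frac{2^N}{|B_{2r}|}\int_{B_{2r}}S_yw(x)\,dy .$$
Integrating against a cutoff, we see that the left side is $O(r^2)$ in $L^1_{loc}$. So short jumps are uniformly negligible, and $I\tilde u_\e-I^\e u_\e\to0$ in $L^1_{loc}$. Thus $I\tilde u_\e\to Vu-f$ in $L^m_{loc}$. By Lemma \ref{stability}, $u\in L^{2s,m}_{loc}(\RN)$ and $Vu-Iu=f$.

\emph{Step 2: penalization.} Take $V\in C^2_b$ that vanishes on $\overline\Omega$, is positive elsewhere, and equals $1$ near infinity. Let $u_j$ be the solution from Step 1 for the potential $V_j=j^{-1}+jV$. Put $A_j=\|u_j\|_\infty$ and $\Omega_\kappa=\{\dist(\cdot,\Omega)<\kappa\}$. We have $\M(\pm u_j)\ge V_j\cdot(\pm u_j)-|f|$.

For $x_1\notin\Omega_\kappa$, apply Lemma \ref{strongMP} i) to $\pm u_j-A_j(1-\chi_{\kappa/4}(\cdot-x_1))-C_\kappa A_j/j$. If $C_\kappa$ is large, this function is a subsolution wherever it is positive. Therefore $|u_j|\le C_\kappa A_j/j$ outside $\Omega_\kappa$. The same lemma applied to $\pm u_j-C_1A_j/j$ then gives $A_j\le C$ for large $j$.

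Now shrink an exterior ball of $\Omega$ concentrically by a small $\kappa$, and let $d$ be the distance to the smaller ball. Fix $0<\beta<s$. By Lemma \ref{barriers} iii) and Lemma \ref{strongMP} i), $|u_j|\le C_\kappa/j+Kd^\beta$, with $K$ independent of $j$ and $\kappa$. Hence $|u_j|\le C_\kappa/j+K(\delta+\kappa)^\beta$. These bounds and Theorem \ref{interior} ii) show that a subsequence of $u_j$ converges uniformly in $\RN$ to a function $u$ that vanishes outside $\Omega$. In $\Omega$ we have $Iu_j=u_j/j-f$. By Lemma \ref{stability}, $u$ solves \eqref{P}.
\end{proof}

\subsection{Estimates up to the boundary} The next bound takes the place of the Green function estimates in \cite{AFLY}.

\begin{lemma}\label{boundary}
Let $u$ solve \eqref{P}, and let $p_\star<q\le m$, $0<\beta<s$, $x_0\in\partial\Omega$ and $0<h\le\diam\Omega$. Then
$$|u(x)|\le CF\,(h+|x-x_0|)^\beta\quad\text{in }\RN,\qquad\text{where}\quad F:=\sup_{h\le r\le3\diam\Omega}r^{2s-\beta}\av{f}{q,B_r(x_0)} .$$
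\end{lemma}

\begin{proof}
We only use $\M(\pm u)\ge-|f|$ in $\Omega$, so it suffices to bound $u$ from above. By Lemma \ref{strongMP} i), $\|u\|_\infty\le CF$. Let $d$ be the distance to the exterior ball at $x_0$, and let $\rho=(h^2+|x-x_0|^2)^{1/2}\ge d$. By Lemma \ref{barriers}, for a small fixed $\e$ the function $\phi=d^\beta+\e\rho^\beta$ satisfies $\M\phi\le-c\rho^{\beta-2s}$ in $\{0<d<d_0\}$.

Let $K=\max u/\phi$ be attained at $x_1$. We must show that $K\le CF$, and we may assume $Kd_0^\beta>\|u\|_\infty$. Put $\rho_1=\rho(x_1)$ and
$$z=u-K\phi+aK\rho_1^\beta\,\chi_{\rho_1/4}(\cdot-x_1).$$
For a small fixed $a>0$ we have $z\le u-Kd^\beta$. So $\{z>0\}\subset\Omega\cap\{d<d_0\}\cap B_{\rho_1/2}(x_1)$. On this set $\M z\ge-|f|+(c-Ca)K\rho_1^{\beta-2s}\ge-|f|$. Lemma \ref{strongMP} i) gives
$$aK\rho_1^\beta=z(x_1)\le C\rho_1^{2s}\av{f}{q,B_{2\rho_1}(x_0)}\le C\rho_1^\beta F.\qedhere$$
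\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
By Proposition \ref{existence}, only the estimate remains. Fix $p_\star<q<m$ and $0<\beta<s$ with $(t-\beta)p<1$. Put $\sigma=2s-t+\frac Np-\frac Nm\ge0$.

Take a Whitney decomposition of $\Omega$ into dyadic cubes $Q_j$, with centres $x_j$ and sides $r_j$. Put $B_j=B_{\sqrt Nr_j}(x_j)$. We choose the cubes so that the balls $4B_j$ lie in $\Omega$ and have bounded overlap. Let $\eta_j\in C_c^\infty(B_j)$ be the associated partition of unity. Let $\mathcal Q$ be the family of dyadic cubes of side $\ell(Q)\le\diam\Omega$ that contain some $Q_j$. Each such cube lies within $C\ell(Q)$ of $\partial\Omega$. As $\partial\Omega$ is Lipschitz, for $a>N-1$ and every dyadic cube $Q$,
\begin{equation}\label{packing}
\sum_{Q'\in\mathcal Q,\ Q'\subset Q}\ell(Q')^a\le C_a\,\ell(Q)^a .
\end{equation}
Set $A_Q=\inf_QM_qf$. Applying \eqref{packing} with $a=N$ to the maximal dyadic cubes in the level sets of $M_qf$, we get
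\begin{equation}\label{carleson}
\sum_{\mathcal Q}|Q|A_Q^m\le C\|M_qf\|_m^m\le C\|f\|_m^m,\qquad\text{and also}\qquad\sum_{\mathcal Q}|Q|\le C .
\end{equation}

Let $F_j=\max\{\ell(Q)^{2s-\beta}A_Q:Q_j\subset Q\in\mathcal Q\}$. Lemma \ref{boundary}, used at the boundary point nearest to $x_j$ with $h=r_j$, gives $|u(x)|\le CF_j(r_j+|x-x_j|)^\beta$. We rescale Theorem \ref{interior} ii) to $B_j$, and use the embedding $L^{2s,m}\subset L^{t,p}$ for functions supported in the unit ball. We find that $g_j=(-\Delta)^{t/2}(\eta_ju)$ satisfies
$$\|g_j\|_p\le Cr_j^\sigma\|f\|_{L^m(4B_j)}+Cr_j^{N/p+\beta-t}F_j .$$
Outside $2B_j$ we have $|g_j(x)|\le Cr_j^{\beta-t}F_j(1+|x-x_j|/r_j)^{-N-t}$. By duality and the maximal theorem, the sum of these tails has $L^p$ norm at most $C\|\sum_jr_j^{\beta-t}F_j\mathbf 1_{Q_j}\|_p$. Therefore
$$\|(-\Delta)^{t/2}u\|_p^p\le C\sum_jr_j^{\sigma p}\|f\|^p_{L^m(4B_j)}+C\sum_jr_j^{N-(t-\beta)p}F_j^p .$$
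Bound $F_j^p$ by the sum over $Q\supset Q_j$, and use \eqref{packing} with $a=N-(t-\beta)p$. The last sum is then at most $C\sum_{\mathcal Q}\ell(Q)^{\sigma p}(|Q|^{1/m}A_Q)^p$.

By \eqref{carleson}, both sums have the form $\sum_{\mathcal Q}\ell(Q)^{\sigma p}b_Q^p$ with $\sum b_Q^m\le C\|f\|_m^m$. If $p\ge m$, such a sum is at most $C\|f\|_m^p$ because $\sigma\ge0$. If $p<m$, the same bound follows from H\"older's inequality, because $\sigma pm/(m-p)\ge N$ and $\sum|Q|\le C$. Finally, $\|u\|_p\le C\|u\|_\infty\le C\|f\|_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{half}]
We saw in Section \ref{maximum} that $p_\star=N$. Apply Theorems \ref{interior} and \ref{global}, together with $\|\nabla u\|_p\le C\|(-\Delta)^{1/2}u\|_p$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{example}}

The function $\kappa(a)=\int_0^\infty(|1+r|^a+|1-r|^a-2)r^{-1-2s}dr$ is strictly convex on $(-1,2s)$ and vanishes at $0$. By the one-dimensional Kelvin transform, $\kappa(a)=\kappa(2s-1-a)$. Hence $\kappa(a)/a<0$ for $-1<a<2s-1$, $a\ne0$. Since $m<N$, we can choose such an $a$ with $(2s-a)m<N$.

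The radially decreasing function $U=-|x|^a/a$ satisfies $D_{x/|x|}U=c|x|^{a-2s}$ with $c>0$, and $D^*U\le C|x|^{a-2s}$. Use the measure that mixes the Dirac mass at $x/|x|$ with a proportion $N\lambda$ of the uniform measure. For small $\lambda$ it gives $\M U\ge\frac c2|x|^{a-2s}$.

Let $\widetilde U$ be smooth and equal to $U$ outside $B_1$. Since $a>-1$, the integrals of $|\widetilde U-U|$ over lines are uniformly bounded. So $\M\widetilde U\ge\frac c2|x|^{a-2s}-C|x|^{-1-2s}\ge0$ outside some ball $B_K$. Therefore $U_r=r^a\widetilde U(\cdot/r)+1/a$, with $0<r<1$, is nonpositive outside $B_1$ and satisfies
$$\M U_r\ge-f_r,\qquad f_r:=Cr^{a-2s}\mathbf 1_{B_{Kr}} .$$
As $r\to0$ we have $\|f_r\|_m\to0$. Let $u_r$ be the solution with datum $f_r$, given by Proposition \ref{existence}. By Lemma \ref{strongMP} i), $u_r\ge U_r=(1-|x|^a)/a>0$ in $B_1\setminus B_r$. Hence $\|u_r\|_{L^1}$ stays bounded away from zero. \qed

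\end{document}
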